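\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\K}{\mathbb K}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\sX}{\mathcal X}
\newcommand{\sO}{\mathcal O}
\newcommand{\sG}{\mathcal G}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Proj}{Proj}
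\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ini}{in}
\renewcommand{\labelenumi}{\alph{enumi})}

\title{Maximal klt degenerations of Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14D06, 14J45, 14E30, 14J50}

\begin{document}

\begin{abstract}
We prove that chains of nontrivial klt degenerations of a klt Fano variety have bounded length, in every dimension. Thus every such variety has a maximal degeneration, and we characterise the maximal ones by a Hilbert--Mumford criterion. For $n\geq 3$ the maximal degenerations of $\PP^n$ need not be toric. This answers a question of Moraga and Z\'u\~niga.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and main results}

The klt degenerations of the projective plane are described by a theorem of Manetti \cite{Man91} and Hacking--Prokhorov \cite{HP10}.

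\begin{theorem}\label{thm:plane}
Every klt degeneration of $\PP^2$ is a $\Q$-Gorenstein deformation of a toric surface $\PP(a^2,b^2,c^2)$ with $a^2+b^2+c^2=3abc$.
\end{theorem}

These surfaces form an unbounded set, but the set has finite depth: one can degenerate $\PP^2$ at most three times in succession, and the process can only stop at a toric surface.

Much less is known in higher dimension. H\"oring and Peternell showed that the tangent sheaf of a singular klt degeneration of $\PP^n$ is unstable \cite{HP24}. The degenerations of $\PP^3$ with canonical singularities are listed in \cite{ADL23, HP24}, and infinite series of klt examples are constructed in \cite{DLT26}. Moraga and Z\'u\~niga asked whether the two features of Theorem \ref{thm:plane} persist for $\PP^3$ \cite[Question 6.4]{MZ25}: does every sequence of nontrivial klt degenerations stop, and is the last term toric?

We answer the first question for all Fano varieties. Throughout, a Fano variety has klt singularities, and $X\leadsto Y$ means that the Fano variety $Y$ is the central fibre of a $\Q$-Gorenstein family whose other fibres are isomorphic to $X$ (Definition \ref{def:degeneration}). The degeneration is nontrivial if $Y\not\simeq X$, and $X$ is \emph{maximal} if it has no nontrivial degeneration.

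\begin{theorem}\label{thm:termination}
For every $n$ there is a positive integer $N$ with the following property. Let $X$ be a Fano variety of dimension $n$, and set
$$
\ell(X):=h^0(X,\sO_X(-NK_X))+n-1-\dim\Aut(X).
$$
\begin{enumerate}
\item Every chain $X\leadsto X_1\leadsto\dots\leadsto X_r$ of nontrivial degenerations has length $r\leq\ell(X)$. In particular it can be extended to a chain ending with a maximal Fano variety.
\item Let $\mathcal Y\to S$ be a $\Q$-Gorenstein family of nontrivial degenerations of $X$ over a variety $S$, in which each isomorphism class occurs finitely many times. Then $\dim S<\ell(X)$.
\end{enumerate}
\end{theorem}

The number $N$ comes from Birkar's theorem on complements. If $X_r$ has a log canonical anticanonical divisor, then a) holds with $N=1$. For $X=\PP^n$ the bound then becomes $\binom{2n+1}{n}-n^2-n-1$, which for the plane is the optimal value three.

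Theorem \ref{thm:termination} says that the degenerations of $X$ are deformations of the maximal ones. A priori, maximality is a condition on all families over all curves. Our second result shows that it can be read off from $X$ itself.

\begin{theorem}\label{thm:criterion}
For a Fano variety $X$ the following are equivalent:
\begin{enumerate}
\item $X$ is maximal.
\item The central fibre of every special test configuration of $X$ is isomorphic to $X$.
\item For every $m\geq1$ and every nonzero $s\in H^0(X,\sO_X(-mK_X))$ such that $(X,\frac1m\dv s)$ is not log canonical, the closure of the orbit $\Aut(X)\cdot s$ contains $0$.
\end{enumerate}
\end{theorem}

The group $\Aut(X)$ is not assumed to be reductive. For $X=\PP^1$, condition c) is Hilbert's description of the binary null forms. If every $s$ gives a log canonical pair, so that c) is empty, the maximality of $X$ is known from the work of Corti, Park and Cheltsov \cite{Cor96, Par01, Che09}.

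For projective spaces we obtain the following picture. In particular the second question of Moraga and Z\'u\~niga has a negative answer.

\begin{theorem}\label{thm:Pn}
\leavevmode
\begin{enumerate}
\item For every $n\geq3$ there is a degeneration of $\PP^n$ that admits no toric degeneration; hence $\PP^n$ has a maximal degeneration that is not toric. The Gorenstein threefold $X_u$ of \cite[Thm.1.5]{ADL23}, which is the third variety in \cite[Thm.1.3]{HP24}, admits no toric degeneration.
\item For $n\geq6$ the degenerations of $\PP^n$ that admit no toric degeneration form an unbounded set.
\item The automorphism group of every maximal degeneration of $\PP^n$ contains $\Gm$. For $n\geq 6$ there is a maximal degeneration of $\PP^n$ whose automorphism group does not contain $\Gm^2$.
\end{enumerate}
\end{theorem}

Part b) contrasts with the surface case: outside a bounded family, the degenerations of smooth del Pezzo surfaces do admit toric degenerations \cite[Thm.1.3]{MZ26}.

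Theorem \ref{thm:termination} also extends a result on weighted projective planes \cite[Thm.1.3]{MZ25} to every dimension.

\begin{corollary}\label{cor:wps}
Fix $n\geq2$. The well-formed weights $(a_0,\dots,a_n)$ for which $\PP(a_0,\dots,a_n)$ has a nontrivial degeneration have density zero.
\end{corollary}

We do not classify the maximal degenerations of $\PP^n$ for any $n\geq3$, and we do not determine the optimal bound in Theorem \ref{thm:termination}.

\subsection{Outline of the paper}
The Cartier index is unbounded on the set of degenerations of $X$, so there is no single Hilbert scheme in which to run a noetherian induction. We use the automorphism group instead. Its dimension increases at every nontrivial step, while the anti-plurigenera stay constant (Section \ref{sec:setup}). On the other hand the stabiliser of a log canonical complement is a torus up to finite index, so Birkar's theorem bounds the dimension of the group by one anti-plurigenus. This proves Theorem \ref{thm:termination} in Section \ref{sec:termination}.

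For Theorem \ref{thm:criterion} we take a general pluri-anticanonical section on a degeneration and compare it with all trivialisations of the family over the punctured curve. In the spirit of Langton \cite{Lan75}, we choose the trivialisation for which the section has the smallest pole. Its leading term then lies outside the null cone, and c) forces the family to be trivial (Section \ref{sec:maximal}). In Section \ref{sec:Pn} we obstruct toric degenerations by singularities of type $D$ or $E$ in codimension two, and we verify c) for a cone by means of the invariants of binary forms.

\section{Notation and basic definitions}

The ground field is $\C$, and our reference for singularities of pairs is \cite{KM98}. A \emph{Fano variety} is a normal projective klt variety $X$ with $-K_X$ ample. Its automorphism group is a linear algebraic group. A \emph{$\Q$-Gorenstein family} of Fano varieties is a flat projective morphism whose fibres are Fano varieties and whose relative anticanonical divisor is $\Q$-Cartier and relatively ample.

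\begin{definition}\label{def:degeneration}
We write $X\leadsto Y$, and call $Y$ a \emph{degeneration} of $X$, if there is a $\Q$-Gorenstein family of Fano varieties $\sX\to C$ over a smooth pointed curve or a disc $(C,0)$ with $\sX_0\simeq Y$ and $\sX_t\simeq X$ for $t\neq0$. A \emph{special test configuration} of $X$ is such a family over $(\A^1,0)$ together with a lift of the standard $\Gm$-action.
\end{definition}

\begin{notation}\label{not:forms}
Set $V_m(X):=H^0(X,\sO_X(-mK_X))$, with the natural action of $\Aut(X)$. For $0\neq s\in V_m(X)$ put $D_s:=\frac1m\dv s$. We say that $s$ is \emph{lc} (resp. \emph{klt}) if the pair $(X,D_s)$ is, and that $s$ is \emph{null} if $0\in\overline{\Aut(X)\cdot s}$.

Let $\omega\neq0$ be a rational $m$-canonical form on a variety, and let $E$ be a prime divisor on a normal birational model. We set
$$
a(E,\omega):=1+\tfrac1m\ord_E\omega .
$$
For $\omega=s^{-1}$ this is the log discrepancy of $E$ with respect to $(X,D_s)$. It equals $A_X(E)-\ord_ED_s$, where $A_X(E)$ is the log discrepancy with respect to $X$. If $E'$ lies over $E$ in a finite extension of the function field, with ramification index $e$, then $a(E',\omega)=e\cdot a(E,\omega)$.
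\end{notation}

We will use two substantial results.

\begin{fact}[{\cite[Thm.1.1]{Bir19}}]\label{fact:birkar}
There is a positive integer $N$, depending only on $n$, such that $V_N(X)$ contains an lc section for every Fano variety $X$ of dimension $n$.
\end{fact}

\begin{fact}[Zhuang, see {\cite[Thm.4.12]{Xu21}}; cf. \cite{BLZ22}]\label{fact:special}
Let $X$ be a Fano variety, and let $\Gamma\sim_\Q-cK_X$ be effective with $0<c<1$. Assume that $(X,\Gamma)$ is lc and has exactly one lc place $E$. Then $E$ induces a special test configuration $\sX$ of $X$. That is, $\sX$ agrees with $X\times\A^1$ over $\A^1\setminus0$, and $\ord_{\sX_0}$ is the monomial valuation with weights $(1,1)$ along $E\times\A^1$ and $X\times0$.
\end{fact}

\section{Degenerations of Fano varieties}\label{sec:setup}

If $-mK_X$ is very ample, it defines a point in the Hilbert scheme of $\PP^{h-1}$, where $h=\dim V_m(X)$. Denote its $\PGL_h$-orbit by $O_m(X)$. The stabiliser is $\Aut(X)$, so
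\begin{equation}\label{eq:orbit}
\dim O_m(X)=\dim\PGL_h-\dim\Aut(X).
\end{equation}
The next lemma is standard.

\begin{lemma}\label{lem:hilbert}
Let $X$ and $Y$ be Fano varieties.
\begin{enumerate}
\item If $X\leadsto Y$, then $\dim V_k(X)=\dim V_k(Y)$ for all $k\geq0$, and every element of $V_k(Y)$ lifts to the family after shrinking the base. Moreover $O_m(Y)\subset\overline{O_m(X)}$ for all sufficiently divisible $m$.
\item If $O_m(Y)\subset\overline{O_m(X)}$ for some $m$, then $X\leadsto Y$. The family can be chosen over an algebraic curve $C$ and isomorphic to $X\times(C\setminus0)$ over $C\setminus0$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) The total space $\sX$ is klt by inversion of adjunction \cite[Thm.5.50]{KM98}. Hence $\sO_\sX(-kK_{\sX/C})$ is Cohen--Macaulay \cite[Cor.5.25]{KM98}, so its restriction to a fibre $\sX_t$ is reflexive and equals $\sO_{\sX_t}(-kK_{\sX_t})$. These restrictions have no higher cohomology by Kawamata--Viehweg vanishing. Thus the direct image is locally free and commutes with base change. For $k=m$ sufficiently divisible, a local frame of the direct image gives a map from a neighbourhood of $0$ to the Hilbert scheme. It sends $0$ into $O_m(Y)$ and the other points into $O_m(X)$.

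b) Choose a smooth pointed curve and a morphism $g:C\setminus0\to\PGL_h$ such that $g(t)\cdot[X]$ tends to $[Y]$. The resulting flat family $\sX\subset\PP^{h-1}\times C$ has normal fibres, so it is normal, and it is a product over $C\setminus0$. Let $H$ be the hyperplane class. After shrinking $C$, the divisor $mK_{\sX/C}+H$ is linearly trivial on $\sX\setminus\sX_0$ and the prime divisor $\sX_0$ is principal. Hence $-mK_{\sX/C}\sim H$.
\end{proof}

\begin{corollary}\label{cor:order}
The relation $\leadsto$ is transitive. If $X\leadsto Y$ is nontrivial, then $\dim\Aut(Y)>\dim\Aut(X)$.
\end{corollary}

\begin{proof}
For transitivity choose $m$ sufficiently divisible for both degenerations and apply Lemma \ref{lem:hilbert}. If $Y\not\simeq X$, then $O_m(Y)$ lies in the boundary of $O_m(X)$, and we conclude by \eqref{eq:orbit}.
\end{proof}

\begin{remark}\label{rem:definitions}
Every projective family with general fibre $\PP^n$ and normal klt central fibre satisfies Definition \ref{def:degeneration}, and its central fibre has Picard number one \cite[Rem.4.2, Prop.4.4]{HP24}. By transitivity, iterated degenerations of $\PP^n$ have Picard number one too.

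When $\rho(X)=1$, the ampleness of $-K_{\sX/C}$ in Definition \ref{def:degeneration} is automatic. Indeed a relatively ample divisor is numerically a positive multiple of $-K_{\sX/C}$ on the general fibre, hence on every fibre by the Hodge index theorem. Thus our setting covers the question in \cite{MZ25}.
\end{remark}

The following construction goes back to Mori \cite{Mor75}; see also \cite[Ex.4.3]{HP24}.

\begin{example}\label{ex:cone}
Let $n\geq2$, and let $g\in\C[x_0,\dots,x_n]$ be a form of degree $d\geq2$ such that the affine hypersurface $\{g=0\}\subset\A^{n+1}$ is klt. Let $y$ be a variable of degree $d$. The family
$$
\{g(x)=ty\}\subset\PP(1,\dots,1,d)\times\A^1
$$
has fibre $\PP^n$ for $t\neq0$. Its central fibre is the cone $X_g:=\Proj\,(\C[x]/(g))[y]$, which is klt. So $\PP^n\leadsto X_g$.
\end{example}

\begin{remark}
Termination fails for normal $\Q$-Gorenstein degenerations with ample anticanonical divisor. Let $y_i$ have degree $2^i$, let $g_i(x,y_1,\dots,y_{i-1})$ be a general form of degree $2^i$, and set
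$$
X_r:=\{g_1=\dots=g_r=0\}\subset\PP(1^{n+1},2,4,\dots,2^r).
$$
Then $X_r$ is a normal cone with $\sO(-K_{X_r})\simeq\sO(n+1)$, and its vertex has multiplicity $2^{rn}$. The equation $g_r=ty_r$ degenerates $X_{r-1}$ to $X_r$, so we get an infinite chain starting with $X_0=\PP^n$.
\end{remark}

\section{Termination}\label{sec:termination}

The first assertion of the next proposition is known, cf. \cite[Thm.6.5]{ABB23}. We include the short argument.

\begin{proposition}\label{prop:aut}
Let $Y$ be a Fano variety of dimension $n$, and let $s\in V_m(Y)$ be lc. Then the identity component of the stabiliser of $\dv s$ in $\Aut(Y)$ is a torus. Consequently
$$
\dim\Aut(Y)\leq\dim V_m(Y)+n-1 .
$$
\end{proposition}

\begin{proof}
Suppose that the stabiliser contains a copy of $\Ga$. This group has no nontrivial characters, so it fixes $s$ and the form $\omega=s^{-1}$. By Rosenlicht's theorem we can write $\C(Y)=F(x)$, where $F$ is the field of invariants and $\Ga$ acts on $x$ by translation. Let $\eta\neq 0$ be a top degree form of $F$ over $\C$. Then $\omega=f\cdot(\eta\wedge dx)^{\otimes m}$ with $f$ invariant, that is, $f\in F$. Thus $\omega$ has a pole of order $2m$ along the divisor $E=\{x=\infty\}$. This gives $a(E,\omega)=-1$, although $s$ is lc.

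A connected linear algebraic group that does not contain $\Ga$ is a torus, and a torus acting faithfully on $Y$ has dimension at most $n$. The orbit of $\dv s$ lies in $|-mK_Y|$, so it has dimension at most $\dim V_m(Y)-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:termination}]
Take $N$ from Fact \ref{fact:birkar}. If $X\leadsto Y$, then Proposition \ref{prop:aut} and Lemma \ref{lem:hilbert} give
\begin{equation}\label{eq:bound}
\dim\Aut(Y)\leq\dim V_N(X)+n-1=\dim\Aut(X)+\ell(X).
\end{equation}

a) By Corollary \ref{cor:order} we have $X\leadsto X_r$ and $\dim\Aut(X_r)\geq\dim\Aut(X)+r$. Hence $r\leq\ell(X)$ by \eqref{eq:bound}. If $V_1(X_r)$ contains an lc section, the same argument applies with $N=1$.

b) We may assume that $S$ is smooth. For $m$ sufficiently divisible, let $P_m\to S$ be the $\PGL_h$-bundle of projective frames of the spaces $V_m(\mathcal Y_\sigma)$, $\sigma\in S$. It has an equivariant morphism $\varphi_m$ to the Hilbert scheme. Hence
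$$
S_m:=\{\sigma\in S\ |\ O_m(\mathcal Y_\sigma)\subset\overline{O_m(X)}\}
$$
is closed. By Lemma \ref{lem:hilbert} these countably many sets cover $S$, so $S=S_m$ for some $m$. The image of $\varphi_m$ then lies in the boundary of $O_m(X)$. Each isomorphism class occurs finitely many times, so the fibre of $\varphi_m$ over a point of $O_m(\mathcal Y_\sigma)$ has dimension $\dim\Aut(\mathcal Y_\sigma)$. Now \eqref{eq:orbit} and \eqref{eq:bound} yield
$$
\dim S+\dim\PGL_h-\dim\Aut(X)-\ell(X)<\dim\PGL_h-\dim\Aut(X),
$$
which is the claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:wps}]
Let $X=\PP(a_0,\dots,a_n)$ be well-formed, with all $a_i\leq B$. The space $V_N(X)$ is spanned by the monomials of degree $N\sum a_i$. If $(x_0\cdots x_n)^N$ is the only one, then $\ell(X)=n-\dim\Aut(X)\leq0$, so $X$ is maximal.

A second monomial gives a nonzero integer vector $(k_i)$ with $k_i\geq-N$ and $\sum k_ia_i=0$. Fix $\varepsilon>0$. If all $a_i\geq\varepsilon B$, then $k_i\leq nN/\varepsilon$, so the weights lie on one of finitely many hyperplanes that do not depend on $B$. This accounts for $O(B^n)$ tuples. There are at most $(n+1)\varepsilon B^{n+1}$ tuples with some $a_i<\varepsilon B$. Since $\varepsilon$ is arbitrary, the number of non-maximal tuples is $o(B^{n+1})$. The well-formed tuples have positive density for $n\geq2$, so the statement also holds relative to them.
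\end{proof}

\section{Maximal Fano varieties}\label{sec:maximal}

We start by comparing two families with the same general fibre.

\begin{lemma}\label{lem:models}
Let $\sX$ and $\sX'$ be $\Q$-Gorenstein families of Fano varieties over a smooth pointed curve $(C,0)$, identified over $C\setminus0$. Let $s$ be a section of $\sO_\sX(-mK_{\sX/C})$ whose restriction $s_0$ to $\sX_0$ is nonzero and lc. Regard $s$ as a rational section of $\sO_{\sX'}(-mK_{\sX'/C})$. Then
$$
\ord_{\sX'_0}s\leq0 .
$$
If $s_0$ is klt and equality holds, the identification extends to an isomorphism $\sX\simeq\sX'$.
\end{lemma}

\begin{proof}
Let $u$ be a uniformiser at $0$, and consider the rational $m$-canonical form $\omega=s^{-1}\otimes(du/u)^{\otimes m}$. Near $\sX_0$ its divisor is $-m\sX_0-\dv s$. By inversion of adjunction the pair $(\sX,\sX_0+\frac1m\dv s)$ is lc near $\sX_0$, and it is plt there if $s_0$ is klt. The divisor $\sX'_0$ has its centre in $\sX_0$, and its log discrepancy for this pair is
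$$
a(\sX'_0,\omega)=-\tfrac1m\ord_{\sX'_0}s .
$$
This proves the inequality. In the plt case, the only divisor with log discrepancy zero and centre in $\sX_0$ is $\sX_0$ itself. So equality implies that $\sX\dashrightarrow\sX'$ is an isomorphism in codimension one. Both spaces are then the $\Proj$ of the same relative anticanonical algebra.
\end{proof}

\begin{notation}
Let $\K$ be the field of Puiseux series in $t$ that are algebraic over $\C(t)$, and let $\nu:\K^*\to\Q$ be the $t$-adic valuation. Given a smooth pointed curve $(C,0)$ and a rational number $\delta>0$, we can embed $\C(C)$ in $\K$ so that $\nu=\delta\cdot\ord_0$, by sending a uniformiser to $t^\delta$. The finite extensions of $\C(C)$ in $\K$ then correspond to finite base changes $(C',0')\to(C,0)$.

If $V$ is a finite-dimensional complex vector space and $0\neq v\in V\otimes\K$, we write $\nu(v)$ for the least valuation of a coordinate of $v$. The coefficient of $t^{\nu(v)}$ in $v$ is denoted by $\ini(v)\in V$.
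\end{notation}

\begin{lemma}\label{lem:maximum}
Let $V$ be a representation of a linear algebraic group $G$, and let $0\neq v\in V\otimes\K$. Assume that $\nu(gv)$ is bounded above as $g$ runs through $G(\K)$. Then the supremum is attained. If it is attained at $g$, then $0\notin\overline{G\cdot\ini(gv)}$.
\end{lemma}

\begin{proof}
\emph{Step 1. The supremum is attained.}
Treating the components of $G$ separately, we may assume that $G$ is connected. Let $v$ be defined over $\C(C)$, where $\nu=\delta\cdot\ord_0$. The coordinates of $gv$ are rational functions on $G\times C$, and on the generic fibre over $C$ they are regular and have no common zero. Choose a smooth variety $\sG$, projective over $C$, whose generic fibre contains $G_{\C(C)}$ as a dense open subset and on which these functions generate an invertible fractional ideal $\sO_\sG(-\Gamma)$. After shrinking $C$ we have $\Gamma=\Gamma_h+\Gamma_0$, with $\Gamma_h$ horizontal and $\Gamma_0$ supported on the fibre $\sG_0$. By properness, a point $g\in G(\K)$ defines a germ of a curve in $\sG$, and $\nu(gv)$ is the valuation of a local equation of $\Gamma$ along this germ.

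We claim that $\Gamma_h\leq0$. Otherwise choose a $\K$-point $p$ of the generic fibre that lies on a component with positive coefficient and on no other component of $\Gamma$. All coordinates of $gv$ are regular at $p$ and vanish there. The generic fibre is smooth, so by the implicit function theorem $G(\K)$ contains points arbitrarily close to $p$ in the topology defined by $\nu$. Then $\nu(gv)$ is unbounded, which proves the claim.

Let $\mu$ be the smallest rational number with $\Gamma_0\leq\mu\,\sG_0$. Then $\mu\,\sG_0-\Gamma$ is effective, so $\nu(gv)\leq\delta\mu$ for all $g$. By minimality of $\mu$, some point of $\sG_0$ is not in the support of $\mu\,\sG_0-\Gamma$. A general curve through this point defines an element $g\in G(\K)$ with $\nu(gv)=\delta\mu$.

\emph{Step 2. The leading term.}
Let $g$ attain the maximum $M$, and write $gv=t^M(\bar v+v')$ with $\bar v=\ini(gv)$ and $\nu(v')>0$. Suppose that $0\in\overline{G\cdot\bar v}$. Then there is a smooth pointed curve $(C',0')$ and a morphism $h:C'\setminus0'\to G$ such that $h\bar v$ vanishes at $0'$. Let $c\geq1$ bound the pole orders at $0'$ of the matrix entries of $h$ on $V$. Embed $\C(C')$ in $\K$ with $\nu=\delta'\cdot\ord_{0'}$, where $0<c\delta'<\nu(v')$. Then $\nu(h\bar v)\geq\delta'$ and $\nu(hv')\geq\nu(v')-c\delta'>0$. Hence $\nu(hgv)>M$, a contradiction.
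\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Set $G:=\Aut(X)$. Clearly a) implies b).

\emph{Step 1. b) implies c).}
Let $s\in V_m(X)$ be nonzero and not lc, and let $c<1$ be the log canonical threshold of $D_s$. Since $-K_X$ is ample, tie-breaking (cf. \cite[8.7.1]{Kol07}) gives an effective divisor $\Gamma\sim_\Q-c'K_X$ with $c'<1$ such that $(X,\Gamma)$ is lc with exactly one lc place $E$, and $E$ is an lc place of $(X,cD_s)$. In particular
$$
\ord_ED_s=A_X(E)/c>A_X(E).
$$
Let $\sX$ be the special test configuration given by Fact \ref{fact:special}. Regard $s$ as a constant section on $X\times\A^1$, and thus as a rational section of $\sO_\sX(-mK_{\sX/\A^1})$. The log discrepancy of $\sX_0$ over $X\times\A^1$ is $A_X(E)+1$, so its discrepancy is $A_X(E)$. Therefore
\begin{equation}\label{eq:vanishing}
\ord_{\sX_0}s=m\,(\ord_ED_s-A_X(E))>0 .
\end{equation}
By b) all fibres of $\sX$ are isomorphic to $X$. So for $k$ sufficiently divisible, the family defines a morphism to the orbit $O_k(X)=\PGL_h/G$. This morphism lifts to $\PGL_h$ over an \'etale neighbourhood $(C,0)$ of the origin, and there $\sX$ becomes isomorphic to $X\times C$. The new trivialisation differs from the original one by a morphism $g:C\setminus0\to G$. By \eqref{eq:vanishing} the vector $g(t)\cdot s\in V_m(X)$ tends to zero as $t\to0$. Hence $s$ is null.

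\emph{Step 2. c) implies a).}
Let $X\leadsto Y$. By Lemma \ref{lem:hilbert} we may assume that the family $\sX\to C$ is algebraic and has a trivialisation over $C\setminus0$. Choose $m\geq2$ such that $-mK_Y$ is very ample. A general element of $V_m(Y)$ is klt by Bertini's theorem, and we lift it to a section $s$ of $\sO_\sX(-mK_{\sX/C})$. Through the trivialisation, $s$ becomes an element of $V_m(X)\otimes\K$.

An element $g\in G(\K)$ is defined after a finite base change, and there it gives another trivialisation of $\sX$ away from $0$. For this trivialisation, $\nu(gs)$ is a positive multiple of $\ord_{X\times0}s$. Applying Lemma \ref{lem:models} with $\sX'=X\times C$ we obtain $\nu(gs)\leq0$. By Lemma \ref{lem:maximum} the maximum of $\nu(gs)$ is attained. After a base change and a change of trivialisation we may assume that it is attained at $g=1$.

Let $u$ be a uniformiser at $0\in C$, and set $e:=-\ord_{X\times0}s\geq0$. The section $s':=u^es$ is regular on $X\times C$ near $X\times 0$, and its restriction to $X\times0$ is a nonzero multiple of $\ini(s)$. By Lemma \ref{lem:maximum} this restriction is not null, so it is lc by c). Now apply Lemma \ref{lem:models} to $s'$, with the two families interchanged. It gives
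$$
e=\ord_{\sX_0}s'\leq0 .
$$
Hence $e=0$. Since $s|_Y$ is klt, the last statement of Lemma \ref{lem:models} shows that $\sX\simeq X\times C$. In particular $Y\simeq X$.
\end{proof}

\begin{remark}
An lc section is never null: apply Lemma \ref{lem:models} to two trivial families. So $X$ is maximal if and only if, for every $m$, the lc sections form exactly the complement of the null cone in $V_m(X)$. Note also that by Theorems \ref{thm:termination} and \ref{thm:criterion} one reaches a maximal degeneration of $X$ by at most $\ell(X)$ successive special test configurations.
\end{remark}

The following property of maximal varieties takes the place of being toric.

\begin{corollary}\label{cor:torus}
Let $X$ be a maximal Fano variety, and let $T\subset\Aut(X)$ be a maximal torus. Then every nonzero $T$-invariant section $s\in V_m(X)$ is lc.
\end{corollary}

\begin{proof}
Let $B=U\rtimes T$ be a Borel subgroup of $\Aut(X)$. The orbit $B\cdot s=U\cdot s$ is closed, since it is an orbit of a unipotent group in an affine space. As $\Aut(X)/B$ is complete, the orbit $\Aut(X)\cdot s$ is closed too. Hence $s$ is not null, and Theorem \ref{thm:criterion} applies.
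\end{proof}

\section{Projective spaces}\label{sec:Pn}

\subsection{An obstruction to toric degenerations}
We say that a normal projective variety has a Du Val singularity of a given type \emph{in codimension two} if a general complete intersection surface has a singular point of that type. The next proposition rests on the fact that cyclic quotient surface singularities deform only to cyclic quotient singularities \cite{KSB88}. We need just an easy case of it.

\begin{proposition}\label{prop:obstruction}
Let $X\leadsto Y$ with $Y$ toric. Let $\eta:X'\to X$ be a small projective birational morphism from a normal variety, possibly the identity. Then $X'$ has no Du Val singularity of type $D$ or $E$ in codimension two.
\end{proposition}

\begin{proof}
\emph{Step 1. Extending $\eta$.}
By Lemma \ref{lem:hilbert} we may assume that the family $\sX\to C$ is algebraic and is a product over $C^*=C\setminus0$. Let $L$ be an $\eta$-ample divisor, and let $\mathcal L$ be the closure of $\eta_*L\times C^*$ in $\sX$. Since $\sX$ is klt, the algebra $\bigoplus_{k\geq0}\sO_\sX(k\mathcal L)$ is finitely generated \cite{BCHM10}. Its $\Proj$ is a small modification $\sX'\to\sX$ that restricts to $X'\times C^*$ over $C^*$. The pair $(\sX',\sX'_0)$ is crepant over $(\sX,\sX_0)$, so it is plt. Thus $Y':=\sX'_0$ is normal and klt, and $f:Y'\to Y$ is birational and crepant.

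\emph{Step 2. The singularities of $Y'$.}
Let $B\sim-K_Y$ be the toric boundary, and set $B':=f^*B$. Then $(Y',B')$ is lc and $K_{Y'}+B'\sim0$. The crepant morphism $f$ is an isomorphism over the smooth variety $Y\setminus B$, so $Y'\setminus B'$ is smooth.

Cut $\sX'$ by $\dim X-2$ general very ample divisors. We obtain a family of surfaces $\mathcal S\to C$ with $K_{\mathcal S}$ $\Q$-Cartier. Its central fibre $S$ is klt, the pair $(S,B_S)$ with $B_S:=B'|_S$ is lc, the divisor $K_S+B_S$ is Cartier, and $B_S$ contains all singular points of $S$. An exceptional curve of the minimal resolution of $S$ therefore has an integral log discrepancy smaller than one with respect to $(S,B_S)$. So it appears with coefficient one in the crepant boundary, and by adjunction it has intersection number two with the rest of that boundary. Hence the resolution graphs are chains, and $S$ has only cyclic quotient singularities.

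\emph{Step 3. Conclusion.}
Suppose that the general fibre of $\mathcal S$ has a point of type $D$ or $E$. Such points specialise to a point $p\in S$. Consider the index one cover of $\mathcal S$ near $p$. Its central fibre is a Gorenstein quasi-\'etale cover of $(S,p)$, so it is smooth or of type $A$. The cover is \'etale over the Du Val points of the nearby fibres. Thus a point of type $A$ deforms to a point of type $D$ or $E$. This is impossible, since the corank of the Hessian of a hypersurface singularity is upper semicontinuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Pn}, a) and b)]
a) The form
$$
g=x_0^2x_3+x_0x_2^2+x_1^3
$$
defines a cubic surface whose only singular point has type $E_6$. The affine cone over this surface is klt \cite[Lemma 3.1]{Kol13}. Regard $g$ as a form in $n+1$ variables. Example \ref{ex:cone} gives a degeneration $X_g$ of $\PP^n$, and the chart $x_3=1$ shows that $X_g$ has an $E_6$-singularity in codimension two. By Proposition \ref{prop:obstruction} it has no toric degeneration. By Theorem \ref{thm:termination} it has a maximal degeneration, and this is a degeneration of $\PP^n$ by Corollary \ref{cor:order}.

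The threefold $X_u$ is a degeneration of $\PP^3$ by \cite[Thm.1.5]{ADL23}. By \cite[Prop.7.10, Prop.7.11]{HP24} it has a small $\Q$-factorialisation $X'$ with a fibration $X'\to\PP^1$ whose general fibre has a $D_5$-point. Outside a finite set, the canonical threefold $X'$ is locally the product of a Du Val surface and a disc. Hence $X'$ has a $D_5$-singularity in codimension two, and Proposition \ref{prop:obstruction} applies again.

b) Let $n\geq6$. Regard $g$ as a form in $n-2\geq4$ variables, and set $R:=(\C[x]/(g))[y]$. By Example \ref{ex:cone}, the ring $R$ is a flat graded degeneration of a standard graded polynomial ring in $n-2$ variables.

Let $(a,b,c)$ be a Markov triple, so that $\PP^2\leadsto P:=\PP(a^2,b^2,c^2)$ by \cite{HP10}. The hyperplane class extends to a $\Q$-Cartier Weil divisor on the total space \cite[Prop.4.6]{HP24}, and it restricts to $\sO_P(abc)$. The argument of Lemma \ref{lem:hilbert}, a) shows that
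$$
R':=\bigoplus_{k\geq0}H^0(P,\sO_P(k\,abc))
$$
is a flat graded degeneration of a polynomial ring in three variables. Here $\Spec R'$ is the quotient of $\A^3$ by $\mu_{abc}$ acting with weights $(a^2,b^2,c^2)$. It is klt, and it has transversal singularities of type $A_{c-1}$ along the image of the third axis, because $c$ divides $a^2+b^2$.

The variety $\Spec(R\otimes R')$ is klt, and $\Gm$ acts on it freely in codimension one. So $Y_{a,b,c}:=\Proj(R\otimes R')$ is klt, and it is a degeneration of $\PP^n$ by Remark \ref{rem:definitions}. Its chart $x_3=1$ is $\Spec R/(x_3-1)\times\Spec R'$. Thus $Y_{a,b,c}$ has singularities of types $E_6$ and $A_{c-1}$ in codimension two. The first excludes toric degenerations. The second shows that these varieties form an unbounded set, since $c$ can be arbitrarily large.
\end{proof}

\subsection{A maximal cone}

\begin{proposition}\label{prop:cone}
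Let $Z=\{g=0\}\subset\PP^n$ be a smooth hypersurface of degree $n\geq4$. Assume that every nonzero element of $V_k(Z)$ is lc, for all $k\geq1$. Then the cone $X_g$ is maximal, and the maximal tori of $\Aut(X_g)$ have dimension one.
\end{proposition}

\begin{proof}
Set $X:=X_g$ and $R:=\C[x]/(g)$. The ring $R$ is factorial by the Lefschetz theorem, and $X=\Proj R[y]$ with $\deg y=n$. The class group of $X$ is generated by $\sO_X(1)$, so automorphisms of $X$ come from graded automorphisms of $R[y]$. These preserve $R$, which is generated in degree one. Since $\Aut(Z)$ is finite, the identity component of $\Aut(X)$ consists of the substitutions
$$
y\mapsto\lambda y+h,\qquad\lambda\in\C^*,\ h\in R_n .
$$
This proves the statement about tori.

We have $V_k(Z)=R_k$ and $V_m(X)=R[y]_{m(n+1)}$. To make this explicit, work in the chart $x_0=1$, and let $\Omega$ be a rational top degree form on $Z$ with divisor $-\{x_0=0\}$. An element $f\in R_k$ corresponds to the form $\Omega^{\otimes k}/f$, and an element
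$$
s=\sum_i s_iy^i\in V_m(X),\qquad s_i\in R_{m(n+1)-ni},
$$
corresponds to $\omega=(\Omega\wedge dy)^{\otimes m}/s$. We fix a section $s$ that is not null. By Theorem \ref{thm:criterion} it suffices to show that $s$ is lc.

\emph{Step 1. The roots of $s$.}
We have $\deg_ys\leq m(n+1)/n<2m$. Regard $s$ as a binary form of degree $2m$ over $F:=\C(Z)$. We claim that all its roots have multiplicity at most $m$.

The scaling $y\mapsto\lambda y$ multiplies $s_iy^i\in V_m(X)$ by $\lambda^{i-m}$. Thus $s$ would be null if $\deg_ys<m$, and so the root at infinity has multiplicity $2m-\deg_ys\leq m$. For the same reason $s$ is not divisible by $(y-h)^{m+1}$ for any $h\in R_n$.

Suppose that a finite root has multiplicity $e>m$. It is the only such root, so it is defined over $F$. Write it as $h/l$ with $h,l\in R$ homogeneous and coprime, and $\deg h=\deg l+n$. By Gauss's lemma $(ly-h)^e$ divides $s$ in $R[y]$. Hence $e(n+\deg l)\leq m(n+1)$, which forces $\deg l=0$. We have just excluded this, so the claim follows.

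\emph{Step 2. A section on $Z$.}
By Step 1 and Hilbert's criterion, there is a homogeneous $\SL_2$-invariant $I$ of binary forms of degree $2m$, of some degree $r>0$, such that $I(s)\neq0$. Every monomial $s_{i_1}\cdots s_{i_r}$ of $I$ satisfies $\sum i_j=rm$. So $I(s)\in R$ is homogeneous of degree $rm(n+1)-nrm=rm$. By our assumption on $Z$, the form $\omega':=\Omega^{\otimes rm}/I(s)$ satisfies
\begin{equation}\label{eq:base}
a(G,\omega')\geq0
\end{equation}
for every divisor $G$ over $Z$. By Notation \ref{not:forms} the same holds for the divisors of any finite extension of $F$.

\emph{Step 3. The section $s$ is lc.}
Let $E$ be a divisor over $X$. If $\ord_E$ is trivial on $F$, then $E$ is a closed point of $\PP^1_F$. In this case $a(E,\omega)=1-e/m$, where $e$ is the multiplicity of the binary form $s$ at this point, and this is nonnegative by Step 1.

Otherwise $\ord_E$ restricts to a multiple of a divisorial valuation of $F$, and the extension of residue fields is transcendental. Over an algebraically closed field, a residually transcendental valuation of the line is the Gauss valuation for a suitable affine coordinate. So there is a finite extension $F'/F$ and a coordinate $z$, given by
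$$
y=\alpha+\beta^2z\qquad\text{with }\alpha,\beta\in F',\ \beta\neq 0,
$$
such that a divisor $E'$ over $E$ is of the form $G\times\PP^1_z$ for a divisor $G$ of $F'$. In this coordinate
$$
\omega=\frac{(\Omega\wedge dz)^{\otimes m}}{s'},\qquad s'=\sum_i s'_iz^i:=\beta^{-2m}s(\alpha+\beta^2z).
$$
The binary form $s'$ is the transform of $s$ by the matrix $\left(\begin{smallmatrix}\beta&\alpha/\beta\\0&1/\beta\end{smallmatrix}\right)\in\SL_2(F')$. Hence $I(s')=I(s)$, and therefore $\ord_GI(s)\geq r\min_i\ord_Gs'_i$. We obtain
\begin{align*}
a(E',\omega)&=1+\ord_G\Omega-\tfrac1m\min_i\ord_Gs'_i\\
&\geq1+\ord_G\Omega-\tfrac1{rm}\ord_GI(s)=a(G,\omega').
\end{align*}
By \eqref{eq:base} this is nonnegative, and thus so is $a(E,\omega)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Pn}, c)]
Let $X$ be a maximal degeneration of $\PP^n$. By \cite[Prop.4.6]{HP24} we have $-K_X\sim(n+1)H$ with $H$ a nonzero effective Weil divisor. So $V_1(X)$ contains a nonzero section that is not lc, and by Corollary \ref{cor:torus} the maximal torus of $\Aut(X)$ is not trivial.

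For $n\geq6$, a general hypersurface of degree $n$ in $\PP^n$ has global log canonical threshold one by a theorem of Pukhlikov \cite[Thm.2]{Puk05}. This is the assumption of Proposition \ref{prop:cone}, which provides the required degeneration.
\end{proof}

\end{document}
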